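\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}

\begin{document}

\title{Powers of Hamilton cycles via high-dimensional expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a simplicial complex whose links are spectral expanders, with balanced vertex weights and polylogarithmic degrees, has a tight Hamilton cycle. From this we deduce a conjecture of Allen, B\"ottcher, H\`an, Kohayakawa and Person on powers of Hamilton cycles in pseudorandom graphs. In particular, an $(n,d,\lambda)$-graph contains the $k$-th power of a Hamilton cycle once $\lambda\le\eps_k(d/n)^{k+1/2}n$; for $k\ge3$ the exponent they obtained was $3k/2$. We also answer their question on the sharpness of the case $k=2$, by constructing graphs which show that the exponent $5/2$ cannot be lowered.
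\end{abstract}

\section{Introduction}

An \emph{$(n,d,\lambda)$-graph} is a $d$-regular graph on $n$ vertices whose adjacency eigenvalues, other than the first, are at most $\lambda$ in absolute value. Put $p=d/n$. By the Expander Mixing Lemma, $|e(X,Y)-p|X||Y||\le\lambda\sqrt{|X||Y|}$ for all sets of vertices $X,Y$, and it is natural to ask which spanning subgraphs this forces. A Hamilton cycle is present when $\lambda\le\eps pn$ \cite{DMMPS}. A $K_{k+1}$-factor is present when $k+1$ divides $n$ and $\lambda\le\eps_kp^kn$ \cite{Mor}; for triangles this was conjectured in \cite{KSS}, and it is optimal by a construction of Alon \cite{Alo}.

The \emph{$k$-th power of a Hamilton cycle} is a cyclic ordering of the vertices in which every $k+1$ consecutive ones form a clique. Allen, B\"ottcher, H\`an, Kohayakawa and Person \cite{ABHKP} studied it under a weaker notion of pseudorandomness. They call a graph on $n$ vertices \emph{$(\eps,p,a,b)$-pseudorandom} if $e(X,Y)=(1\pm\eps)p|X||Y|$ for all disjoint $X,Y$ with $|X|\ge\eps p^an$ and $|Y|\ge\eps p^bn$. An $(n,d,\lambda)$-graph has this property when $\lambda\le\eps^2p^{1+(a+b)/2}n$.

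\begin{thm*}[\cite{ABHKP}]
For $k\ge2$ and $\beta>0$ there is $\eps>0$ such that the following holds for graphs $G$ on $n$ vertices with minimum degree at least $\beta pn$. If $G$ is $(\eps,p,1,2)$-pseudorandom, it contains the square of a Hamilton cycle. If $G$ is both $(\eps,p,k-1,2k-1)$- and $(\eps,p,k,k+1)$-pseudorandom, it contains the $k$-th power of a Hamilton cycle.
\end{thm*}

In spectral terms, this asks for $\lambda\le\eps p^{5/2}n$ when $k=2$ and for $\lambda\le\eps p^{3k/2}n$ when $k\ge3$. To our knowledge these conditions have not been improved. In their concluding remarks the authors conjecture that $(\eps,p,k-1,k)$-pseudorandomness suffices for every $k$, and they leave open whether the case $k=2$ is sharp. We settle both problems.

\begin{thm}\label{thm:powers}
For $k\ge2$ and $\beta>0$ there are $\eps>0$ and $n_0$ such that every $(\eps,p,k-1,k)$-pseudorandom graph on $n\ge n_0$ vertices with minimum degree at least $\beta pn$ contains the $k$-th power of a Hamilton cycle. In particular, so does every $(n,d,\lambda)$-graph with $n\ge n_0$ and $\lambda\le\eps^2(d/n)^{k+1/2}n$.
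\end{thm}

\begin{thm}\label{thm:sharp}
There is an absolute constant $C$ such that for every odd prime power $q$ and every integer $t\ge1$ there is an $(n,d,\lambda)$-graph with
\[
n=t(q^4+1),\qquad d=tq^3,\qquad \lambda\le C(d/n)^{5/2}n
\]
which does not contain the square of a Hamilton cycle.
\end{thm}

For $t=1$ these graphs have $d=\Theta(n^{3/4})$ and $\lambda=O(\sqrt d)$. For large $q$ they are $(\eps,p,a,b)$-pseudorandom for any fixed $\eps>0$ and reals $a,b$ with $a+b<3$. Thus the square of a Hamilton cycle needs polynomially more pseudorandomness than a triangle factor. We do not prove that Theorem~\ref{thm:powers} is sharp for $k\ge3$.

Theorem~\ref{thm:powers} comes from a statement about complexes. In a $k$-dimensional complex, a \emph{tight path} is a sequence of distinct vertices in which every $k+1$ consecutive ones form a cell, and a \emph{tight Hamilton cycle} is a cyclic ordering of all the vertices with this property. We work with a probability measure $\mu$ on the top cells, and call the complex an \emph{$\eps$-expander} if the random walks on its links have nontrivial spectrum in $[-\eps,\eps]$ (see \S\ref{sec:complexes}).

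\begin{thm}\label{thm:complex}
For $k\ge2$ there is $\eps>0$ such that the following holds for large $n$. Let $\mu$ be a $k$-dimensional $\eps$-expander on $n$ vertices, and suppose that for every vertex $v$ and every ordered cell $\sigma$ with $k$ vertices
\[
\mu(v)=\frac{1\pm\eps}{n},\qquad \mu(v\mid\sigma)\le(\log n)^{-1000},\qquad \mu(\sigma)\ge n^{-k-1}.
\]
Then the complex has a tight Hamilton cycle.
\end{thm}

The expansion enters through an idea of Parzanchevski \cite{Par}. To prove a mixing lemma for complexes he counts \emph{galleries}, which are chains of cells each obtained from the previous one by dropping its oldest vertex and adding a new one. He shows that a concentrated spectrum allows one to replace galleries of one dimension by galleries of the dimension below, and repeats this until only vertices remain. A tight path is a gallery without repeated vertices, and we need the descent in the form of an operator inequality.

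\begin{defn}
Let $\Omega_j$ be the set of ordered cells with $j$ vertices. For $1\le j\le k$, the \emph{gallery operator} $T_j$ and the operators $D_j,U_j$ between $L^2(\Omega_j,\mu)$ and $L^2(\Omega_{j-1},\mu)$ are
\begin{align*}
(T_jf)(v_1,\dots,v_j)&=\sum_v\mu(v\mid v_1\dots v_j)\,f(v_2,\dots,v_j,v),\\
(D_jf)(v_1,\dots,v_{j-1})&=\sum_v\mu(v\mid v_1\dots v_{j-1})\,f(v_1,\dots,v_{j-1},v),\\
(U_jg)(v_1,\dots,v_j)&=g(v_2,\dots,v_j).
\end{align*}
We let $T_0$ be the identity, and $\Pi$ the projection of $L^2(\Omega_k,\mu)$ on the constants.
\end{defn}

\begin{lem}[Descent Lemma]\label{lem:descent}
In an $\eps$-expander, $\|T_j^m-U_jT_{j-1}^{m-1}D_j\|\le m\eps$ for $1\le j\le k$ and $m\ge1$. Consequently $\|T_k^k-\Pi\|\le\binom{k+1}2\eps$.
\end{lem}

The last bound also applies to the adjoint, so galleries mix rapidly even when they keep changing direction. This lets us build absorbers from galleries alone, and it is why no larger common neighbourhoods than those of $k$ vertices are needed in Theorem~\ref{thm:powers}.

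The remaining methods are adapted from earlier work. Absorption is due to R\"odl, Ruci\'nski and Szemer\'edi \cite{RRS}. Giving each reservoir vertex its own absorber follows \cite{KO,ABHKP}, and the zigzag shape of ours follows Nenadov and \v Skori\'c \cite{NS}. Janson's inequality is combined with a Hall-type theorem as in \cite{CFNS}. Weighted random tight walks are used for dense hypergraphs in \cite{GGJKO}, and discarding vertices to keep a nibble uniform goes back to \cite{AKS}. For expansion in links see \cite{DK,Opp}, and for related bounds on sweep operators see \cite{AP}.

After the preliminaries in \S\ref{sec:complexes}, we prove the Descent Lemma and Theorem~\ref{thm:complex} in \S\ref{sec:main}. Theorems~\ref{thm:powers} and~\ref{thm:sharp}, and a version for Hodge Laplacians, are proved in \S\ref{sec:app}. Some problems are collected in \S\ref{sec:questions}.

\section{Weighted complexes}\label{sec:complexes}

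A \emph{weighted $k$-complex} on a set $V$ of $n$ vertices is a probability measure $\mu$ on ordered $(k+1)$-tuples of distinct vertices which is invariant under permuting the entries. For a shorter tuple $\tau$, let $\mu(\tau)$ be the probability that the random tuple begins with $\tau$. The \emph{cells} are the tuples with $\mu(\tau)>0$, including the empty one. We write $\mu(\tau'\mid\tau)=\mu(\tau\tau')/\mu(\tau)$, and $g(S)=\sum_{v\in S}g(v)$ for a function $g$ on $V$. Whenever we condition on a cell, it has at most $k$ vertices. By averaging, a bound $\mu(v\mid\sigma)\le\rho$ for all $\sigma\in\Omega_k$ extends to all smaller cells.

The \emph{random gallery} is the stationary sequence $(v_i)$ in which $v_{i+1}$, given the past, has law $\mu(\cdot\mid v_{i-k+1}\dots v_i)$. Any $k+1$ consecutive terms have law $\mu$, and the law of the sequence is invariant under reversal. Hence it can be \emph{revealed outwards} from any position: each vertex next to the revealed interval has conditional law $\mu(\cdot\mid\tau)$, where $\tau$ consists of the nearest revealed vertices (at most $k$ of them).

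\subsection{Spectrum}

For a cell $\tau$ with at most $k-1$ vertices, the \emph{link} of $\tau$ has vertex weights $\mu(u\mid\tau)$ and edge weights $\mu(uv\mid\tau)$. Let $\lambda(\tau)$ be the norm of the matrix
\[
M_\tau(u,v)=\frac{\mu(uv\mid\tau)-\mu(u\mid\tau)\mu(v\mid\tau)}{\sqrt{\mu(u\mid\tau)\mu(v\mid\tau)}},
\]
indexed by the vertices of positive weight. This is the nontrivial spectral radius of the random walk on the link. We say that $\mu$ is an \emph{$\eps$-expander} if $\lambda(\tau)\le\eps$ for all such $\tau$, including the empty cell. The following criterion is used in \S\ref{sec:app}. Here and below $J$ is the all-ones matrix.

\begin{lem}\label{lem:link}
Let the vertices of the link of $\tau$ be split as $L\cup L'$, and let $\delta$ be small. Suppose that $\mu(L'\mid\tau u)\le\delta$ for every $u$ in the link, and that for $u,v\in L$
\[
\mu(u\mid\tau)=\frac{1\pm\delta}{|L|},\qquad \mu(uv\mid\tau)=(1\pm\delta)\frac{A(u,v)}{p|L|^2},
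\]
where $p>0$ and $A$ is a symmetric $0/1$ matrix with $\|A-pJ\|\le\delta p|L|$. Then $\lambda(\tau)=O(\sqrt\delta)$.
\end{lem}

\begin{proof}
The row sums of $A$ are $O(p|L|)$. So the $L\times L$ block of $M_\tau$ differs from $(A-pJ)/(p|L|)$ by a symmetric matrix with absolute row sums $O(\delta)$, and it has norm $O(\delta)$. Let $P$ be the walk operator of the link, and let $f$ be supported on $L'$. By Cauchy--Schwarz, $(Pf)^2\le\delta P(f^2)$ pointwise and $(\E f)^2\le\delta\,\E f^2$. Thus the columns of $M_\tau$ indexed by $L'$ form a matrix of norm at most $2\sqrt\delta$, and so do the rows.
\end{proof}

\subsection{Three tools}

\emph{Freedman's inequality} \cite{Fre}. A martingale with increments bounded by $b$, whose conditional variances sum to at most $s$, ever moves distance $x$ from its start with probability at most $2\exp(-x^2/(2s+2bx))$. In particular, if adapted random variables in $[0,b]$ have conditional expectations summing to at most $m$, then
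\begin{equation}\label{eq:chernoff}
\Pr(\text{their sum exceeds }2m)\le2e^{-m/(4b)}.
\end{equation}

\emph{Janson's inequality} \cite{Jan}. Let $R\subseteq V$ contain each vertex independently with probability $\eta$, and let $Z=\sum_Bc_B\mathbf 1[B\subseteq R]$, where $B$ runs over nonempty sets and $c_B\ge0$. Then
\[
\Pr(Z=0)\le\exp\bigl(-(\E Z)^2/(2\Delta)\bigr),\qquad \Delta=\sum_{B\cap B'\ne\varnothing}c_Bc_{B'}\,\eta^{|B\cup B'|}.
\]
(The weights are obtained from the usual statement by repeating sets.)

\emph{Haxell's theorem} \cite{Hax}. Let $\mathcal B_i$, $i\in I$, be families of sets of size at most $h$. Suppose that for every nonempty $I'\subseteq I$ and every set $F$ with $|F|\le2h|I'|$, some member of $\bigcup_{i\in I'}\mathcal B_i$ misses $F$. Then one can choose pairwise disjoint sets $B_i\in\mathcal B_i$, $i\in I$.

\section{The main theorems}\label{sec:main}

\begin{proof}[Proof of the Descent Lemma]
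For $f,g\in L^2(\Omega_j,\mu)$ we have
\[
\langle g,(T_j-U_jD_j)f\rangle=\sum_{\tau\in\Omega_{j-1}}\mu(\tau)\sum_{u,v}\bigl(\mu(uv\mid\tau)-\mu(u\mid\tau)\mu(v\mid\tau)\bigr)g(u\tau)f(\tau v).
\]
Bounding each inner sum by means of $\lambda(\tau)\le\eps$, and applying Cauchy--Schwarz to the outer one, gives $\|T_j-U_jD_j\|\le\eps$. All three operators are contractions, so replacing the factors of $T_j^m$ one at a time gives $\|T_j^m-(U_jD_j)^m\|\le m\eps$. Since $D_jU_j=T_{j-1}$, this is the first claim. Apply it with $m=j$ for $j=k,k-1,\dots,1$, and note that $U_k\cdots U_1D_1\cdots D_k=\Pi$.
\end{proof}

For the rest of this section $\mu$ is as in Theorem~\ref{thm:complex}, $\eps$ is small, $n$ is large, and implicit constants depend only on $k$. Put
\[
K=T_k^k,\qquad \rho=(\log n)^{-1000},\qquad h=\lceil\log n\rceil^5,\qquad t_0=\lceil(k+2)\log_2n\rceil,\qquad t=4t_0^2+1,
\]
so that $\rho\le h^{-190}$. The Markov kernel $K$ on $\Omega_k$ passes from $k$ consecutive vertices of the random gallery to the next $k$, and its adjoint $K^*$ passes to the previous $k$. By the Descent Lemma, $\|K-\Pi\|\le1/2$. If $M$ is a product of at least $t_0$ factors, each equal to $K$ or $K^*$, then $\|M-\Pi\|\le2^{-t_0}$. As $\mu\ge n^{-k-1}$ on $\Omega_k$, it follows that
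\begin{equation}\label{eq:mix}
\tfrac12\mu(b)\le M(a,b)\le\tfrac32\mu(b)\qquad(a,b\in\Omega_k).
\end{equation}

\subsection{Bridges and gadgets}

Let $Y=(Y_s)$ be a random array of vertices, whose indices we call \emph{slots}. We say that $Y$ is \emph{spread with load} $w\colon V\to[0,\infty)$ if, for every nonempty set $I$ of slots and all vertices $y_s$,
\begin{equation}\label{eq:spread}
\Pr(Y_s=y_s\text{ for all }s\in I)\le(3\rho)^{|I|-1}\min\Bigl\{3\rho,\ \sum_{s\in I}w(y_s)\Bigr\}.
\end{equation}
If $Y$ is spread with load $w$, and given $Y$ the array $Y'$ is spread with load $w'_Y$, then $(Y,Y')$ is spread with load $w+\E w'_Y$. To see this, treat separately the sets $I$ which contain a slot of $Y$ and those which do not.

Fix $M_1,\dots,M_t\in\{K,K^*\}$. The \emph{bridge} from $\sigma$ to $\sigma'$ is the Markov chain $\sigma=\omega_0,\omega_1,\dots,\omega_t$ with these kernels, conditioned on $\omega_t=\sigma'$. Its slots are the entries of $\omega_1,\dots,\omega_{t-1}$. Let $f_s$ be the law of slot $s$ in the unconditioned chain started at $\sigma$, and $f'_s$ its law in the unconditioned reversed chain started at $\sigma'$.

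\begin{lem}\label{lem:bridge}
The bridge is spread with load $3\sum_s(f_s+f'_s)$.
\end{lem}

\begin{proof}
In an unconditioned chain the slots are revealed one at a time, and each takes any given value with conditional probability at most $\rho$. So $f_s,f'_s\le\rho$, and prescribed values on $I$ occur in the forward chain with probability at most $f_s(y_s)\rho^{|I|-1}$, where $s$ is the first slot of $I$ to be revealed. The same holds for the reversed chain.

Suppose that there are $0\le a<b\le t$ with $b-a\ge t_0$ such that $I$ has no slot in $\omega_{a+1},\dots,\omega_{b-1}$. Apply \eqref{eq:mix} to $M_{a+1}\cdots M_b$ and to $M_1\cdots M_t$, and reverse time after step $b$. This bounds the probability in \eqref{eq:spread} by $3P^+P^-$, where $P^+$ is the probability that the forward chain meets the conditions up to time $a$, and $P^-$ is the probability that the reversed chain meets those from time $b$ on. This gives \eqref{eq:spread}.

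Otherwise $|I|\ge t/t_0-1\ge3t_0$. The conditioning multiplies probabilities by at most $2n^{k+1}\le3^{|I|-1}$, and \eqref{eq:spread} follows again.
\end{proof}

We write $\sigma\Rightarrow\sigma'$ for the bridge in which all the kernels are $K$. Its load is $\phi_\sigma+\phi'_{\sigma'}$, where $\phi_\sigma(v)$ is three times the expected number of visits to $v$ among the $k(t-1)$ vertices which follow $\sigma$ in the random gallery, and $\phi'_\sigma$ is defined likewise with the preceding vertices. If $\mu(S\mid\tau)\le\theta$ for all cells $\tau$, then revealing the gallery outwards from the visit to $v$ shows that
\begin{equation}\label{eq:phi}
\sum_{\sigma\in\Omega_k\cap S^k}\mu(\sigma)\phi_\sigma(v)\le3kt\,\mu(v)\,\theta^k\le\theta^k\frac hn,
\end{equation}
and similarly for $\phi'$. We may always take $S=V$ and $\theta=1$.

A \emph{request} is a triple $(x,\sigma,\sigma')$ with $\sigma,\sigma'\in\Omega_k$, where the \emph{root} $x$ is a vertex or the symbol $\ast$. If $x=\ast$, the \emph{gadget} of the request is the bridge $\sigma\Rightarrow\sigma'$. Otherwise put $m=(t-1)/2$, which is even, and generate the gadget as follows.
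\begin{enumerate}
\item Reveal the $k$ vertices $a_0$ before $x$ and the $k$ vertices $b_0$ after $x$ in a random gallery through $x$.
\item Take the bridge $a_0,b_1,a_1,b_2,a_2,\dots,b_m,a_m,b_0$ with kernels $K,K^*,K,\dots,K^*,K$.
\item Take independent bridges $\sigma\Rightarrow a_0$, $b_i\Rightarrow a_{i+1}$ for $0\le i<m$, and $b_m\Rightarrow\sigma'$.
\end{enumerate}
The slots of the gadget are all the vertices generated. If these, together with $x$ and the entries of $\sigma,\sigma'$, are distinct, then
\begin{gather*}
\sigma\Rightarrow a_0\,x\,b_0\Rightarrow a_1b_1\Rightarrow a_2b_2\Rightarrow\dots\Rightarrow a_mb_m\Rightarrow\sigma',\\
\sigma\Rightarrow a_0b_1\Rightarrow a_2b_3\Rightarrow\dots\Rightarrow a_{m-2}b_{m-1}\Rightarrow a_mb_0\Rightarrow a_1b_2\Rightarrow\dots\Rightarrow a_{m-1}b_m\Rightarrow\sigma'
\end{gather*}
are tight paths from $\sigma$ to $\sigma'$. Both contain all the slots, and only the first contains $x$.

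\begin{lem}\label{lem:gadget}
The gadget of $(x,\sigma,\sigma')$ has at most $h$ slots. It is spread with a load $w=\alpha_x+\phi_\sigma+\phi'_{\sigma'}$, where $\alpha_\ast=0$ and $\alpha_x$ does not depend on $\sigma,\sigma'$. Moreover $w\le h\rho$, $w(V)\le h$, and $\sum_{x\in V}\alpha_x(v)\le h$ for every $v$.
\end{lem}

\begin{proof}
There are $O(t^2)=O(\log^4n)$ slots. The array of step 1 is spread, with load the sum of the laws of its slots. Compose it with the bridges. The resulting $\alpha_x$ is the sum of this load, the expected load of the bridge in step 2, and $\sum_{i=0}^m\E(\phi'_{a_i}+\phi_{b_i})$. Thus $w$ is a sum of $O(t^2)$ probability distributions, each bounded by $\rho$, which gives the bounds on $w$.

Now let $x$ be random with law $\mu$. Then $a_0$ and $b_0$ each have law $\mu$. Every other tuple of step 2 is at least $t_0$ steps from one end of its bridge, so by \eqref{eq:mix} its law is at most three times its law in the unconditioned chain from the other end, that is, at most $3\mu$. Hence $\sum_x\mu(x)\alpha_x(v)=O(t^2)\mu(v)$, and the last claim follows.
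\end{proof}

\subsection{Linking inside a random set}

We say that a set of requests can be \emph{realized in} $R\subseteq V$ if one can choose an outcome of positive probability for each gadget so that all the slots, over all the gadgets, are distinct vertices of $R$.

\begin{lem}\label{lem:linking}
Let $R$ contain each vertex independently with probability $\eta\ge h^{-8}$. With probability $1-o(1)$, every set of requests whose loads sum to at most $\eta h^{-5}$ at each vertex can be realized in $R$.
\end{lem}

\begin{proof}
Put $\zeta=\eta h^{-5}$. Fix $j\ge1$ requests of total load at most $\zeta$, and a set $F$ of at most $2hj$ vertices. Let $Y$ be the gadget of a uniformly chosen one of these requests. By \eqref{eq:spread}, for any set $S$ of $s\ge1$ vertices,
\[
\Pr(Y\text{ contains }S)\le h^s(3\rho)^{s-1}s\,\zeta/j.
\]
So $Y$ meets $F$ with probability at most $2h^2\zeta=o(1)$. By \eqref{eq:spread} and $w(V)\le h$, it repeats a vertex with probability at most $3\rho h^3=o(1)$.

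Let $\pi(B)$ be the probability that $Y$ misses $F$, has no repetitions, and has vertex set $B$. Apply Janson's inequality with $c_B=\pi(B)\eta^{-|B|}$. We have $\E Z\ge1/2$, and
\[
\Delta\le\max_{|B|\le h}\sum_{\varnothing\ne S\subseteq B}\eta^{-|S|}\Pr(Y\text{ contains }S)
\le\frac{h^2\zeta}{\eta j}\sum_{s\ge1}s\Bigl(\frac{3\rho h^2}{\eta}\Bigr)^{s-1}\le\frac2{h^3j}.
\]
Thus, except with probability $e^{-h^3j/16}$, one of the $j$ gadgets has an outcome without repetitions inside $R\setminus F$. There are at most $(n+1)^{(2k+1+2h)j}\le e^{h^2j}$ choices for the requests and for $F$. So with probability $1-o(1)$ this holds for all $j$ and all choices at once, and Haxell's theorem completes the proof.
\end{proof}

\subsection{Covering by long paths}

In the next two lemmas $A\subseteq V$ satisfies $\mu(A\mid\tau)\le3/h$ for every cell $\tau$. We put $V'=V\setminus A$ and $n'=|V'|=(1-o(1))n$.

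\begin{lem}\label{lem:balance}
There is a weighted complex $\nu$ on $V'$, with $\nu(v)=1/n'$ for all $v\in V'$, which is supported on the top cells inside $V'$ and satisfies $\mu/2\le\nu\le2\mu$ on them.
\end{lem}

\begin{proof}
Give each unordered top cell inside $V'$ the total weight of its orderings. The weighted degree of every vertex of $V'$ is then $(k+1)(1\pm2\eps)/n$. Let $r(v)$ be its excess over the average, so $|r(v)|\le4(k+1)\eps/n$.

For each $\sigma\in\Omega_k$ inside $V'$ and $u,v\in V'$, introduce an arc from $u$ to $v$ of capacity $\frac14\mu(\sigma)\mu(u\mid\sigma)\mu(v\mid\sigma)$. Sending flow along this arc means moving that much weight from the cell $\sigma u$ to the cell $\sigma v$, which changes only the degrees of $u$ and $v$. A flow within the capacities changes the weight of each cell by at most a quarter. So it suffices to find such a flow with net outflow $r$, and then to normalize. By the max-flow min-cut theorem and the symmetry of the capacities, it is enough to show that the cut around any $S\subseteq V'$ with $|S|\le n/2$ has capacity at least $|r(S)|$.

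In terms of the random gallery, this capacity is
\[
\tfrac14\Pr\bigl(v_1\in S,\ v_2,\dots,v_{k+1}\in V',\ v_{k+2}\in V'\setminus S\bigr).
\]
Since $k\ge2$, the vertex $v_{k+2}$ is one of $v_{k+1},\dots,v_{2k}$. Hence $\|K-\Pi\|\le1/2$ gives
\[
\Pr(v_1\in S,\ v_{k+2}\notin S)\ge\tfrac12\mu(S)(1-\mu(S))\ge\tfrac15\mu(S).
\]
Avoiding $A$ costs at most $3(k+1)\mu(S)/h$. The capacity is therefore at least $|S|/(80n)\ge|r(S)|$.
\end{proof}

\begin{lem}\label{lem:cover}
The set $V'$ can be partitioned into tight paths $P_1,\dots,P_N$, each with $h^{15}$ vertices, and a set $W$ with $|W|\le N$, so that the following holds. If $\sigma'_i$ and $\sigma_i$ are the first and the last $k$ vertices of $P_i$, then for every $v\in V$
\[
\sum_{x\in W}\alpha_x(v)+\sum_{i=1}^N\bigl(\phi_{\sigma_i}(v)+\phi'_{\sigma'_i}(v)\bigr)=O(h^{-14}).
\]
\end{lem}

\begin{proof}
Take $\nu$ from Lemma~\ref{lem:balance}. For a cell $\tau$ inside $V'$ we have $\mu(\tau)/3\le\nu(\tau)\le2\mu(\tau)$, so $\nu(v\mid\tau)\le6\rho$. Let $\mathcal G$ consist of the functions $\nu(\cdot\mid\tau)$, $\mu(\cdot\mid\tau)$ and $x\mapsto\alpha_x(v)/h$, for all $\tau$ and $v$. There are $n^{O(1)}$ of them, and each $g\in\mathcal G$ satisfies $0\le g\le6\rho$ and $g(V')\le1$. Put
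\[
\ell=h^{15},\quad \theta_*=h^{-16},\quad \delta=h^{-50},\quad c=10\ell\delta,\quad \kappa=\frac{(1+c)\ell}{2n'},\quad \theta_i=1-i\kappa.
\]
We define random sets $V'=S_0\supseteq S_1\supseteq\cdots$, ending at the first $i$ with $\theta_i\le2\theta_*$. There are at most $2n'/\ell$ steps, and $\theta_i\ge\theta_*$ throughout. We stop early if the following condition fails:
\begin{equation}\label{eq:invariant}
\bigl|g(S_i)/\theta_i-g(V')\bigr|\le\delta\qquad\text{for all }g\in\mathcal G.
\end{equation}

Assume \eqref{eq:invariant}, and let $P$ be a random $\nu$-gallery of $\ell$ vertices, conditioned to consist of distinct vertices of $S_i$. When an unconditioned gallery is revealed outwards, each vertex is a new element of $S_i$ with conditional probability $(1\pm2\delta)\theta_i$. Revealing from each of the $\ell$ positions in turn, we find that every $v\in S_i$ lies on $P$ with probability $m_v=(1\pm c)\ell/(\theta_in')$. Revealing from an end, we find that $P$ begins, or ends, with a given $\sigma\in\Omega_k\cap S_i^k$ with probability at most $4\mu(\sigma)\theta_i^{-k}$.

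The numbers $e_v=2\kappa/\theta_i-m_v$ lie in $[0,2c\ell/(\theta_in')]$, and their sum over $S_i$ is at most $4c\ell<1$. Toss a fair coin. On heads, add $P$ to our collection of paths and remove its vertices from $S_i$. On tails, \emph{discard} at most one vertex from $S_i$, choosing $v$ with probability $e_v$. This defines $S_{i+1}$, and every vertex of $S_i$ is removed with probability exactly $\kappa/\theta_i$.

It follows that $g(S_i)/\theta_i$ is a martingale for each $g\in\mathcal G$. The weight removed in one step is at most $6\ell\rho$ and has conditional mean at most $2\kappa$. So the increments are at most $6\ell\rho/\theta_*$, and the conditional variances sum to at most $12\ell\rho/\theta_*^2\le12h^{-143}$. By Freedman's inequality, with probability $1-o(1)$ the process does not stop early.

Let $W$ consist of the final set $S_i$ and the discarded vertices. The conditional expectations of the discarded $g$-weight sum to at most $2c/\theta_*\le\theta_*/2$. By \eqref{eq:chernoff} and \eqref{eq:invariant}, with probability $1-o(1)$ we have $g(W)\le4\theta_*$ for all $g\in\mathcal G$. This gives $\sum_{x\in W}\alpha_x(v)\le4h^{-15}$. It also gives $|W|\le4\theta_*n'$, so that $N=(n'-|W|)/\ell\ge|W|$.

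Finally, \eqref{eq:invariant} gives $\mu(S_i\mid\tau)\le2\theta_i$. By \eqref{eq:phi}, the two ends of the path chosen at any step contribute $O(h/n)$ in conditional expectation to the load at $v$. The sum over all steps is $O(h^{-14})$, and \eqref{eq:chernoff} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:complex}]
Independently, put each vertex in $R_1$ with probability $h^{-8}$, in $R_2$ with probability $h^{-1}$, and otherwise in neither. Also sample $\lceil4h^{-8}n\rceil$ independent tuples from $(\Omega_k,\mu)$, called \emph{ports}. Let $A^*$ be the union of $R_1$, $R_2$ and the ports. With probability $1-o(1)$ all of the following hold.
\begin{enumerate}
\item The conclusion of Lemma~\ref{lem:linking} holds for $R_1$ and for $R_2$.
\item $1\le|R_1|\le2h^{-8}n$, and $\mu(A^*\mid\tau)\le3/h$ for every cell $\tau$.
\item $\sum_{x\in R_1}\alpha_x+\sum_{\text{ports }\omega}(\phi_\omega+\phi'_\omega)\le h^{-6}$ at every vertex.
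\item At least three quarters of the ports are disjoint from $R_1\cup R_2$ and from all other ports.
\end{enumerate}
Indeed, (2) and (3) follow from \eqref{eq:chernoff}, since by Lemma~\ref{lem:gadget} and \eqref{eq:phi} the sum in (3) has expectation $O(h^{-7})$. Item (4) follows from Markov's inequality, since each port fails with probability $O(1/h)$.

Write $R_1=\{x_1,\dots,x_r\}$, and take ports $\omega_0,\dots,\omega_r$ as in (4). By (3), the requests $(x_i,\omega_{i-1},\omega_i)$ can be realized in $R_2$. Concatenating the paths through the roots gives a tight path $P_0$ from $\omega_0$ to $\omega_r$, with vertex set $A$ satisfying $R_1\subseteq A\subseteq A^*$. By switching gadgets to their second path, we can delete any subset of $R_1$ from $P_0$ without changing its ends or losing any other vertex.

Apply Lemma~\ref{lem:cover} to $A$, and arrange $P_0,P_1,\dots,P_N$ cyclically. Make a request from the end of each path to the beginning of the next, using every vertex of $W$ as a root once and $\ast$ for the remaining roots. The total load is at most $O(h^{-14})+2h\rho\le h^{-13}$, so these requests can be realized in $R_1$. Join the paths by the gadgets, passing through their roots, and delete from $P_0$ the vertices of $R_1$ which these gadgets use. The result is a tight Hamilton cycle.
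\end{proof}

\section{Applications}\label{sec:app}

We begin with the expanders of \cite{Par}. Let $\Delta_j^+$ and $\Delta_j^-$ be the upper and lower Hodge Laplacians of an unweighted complex. The nontrivial spectrum of $\Delta_j^+$ is its spectrum on the reduced $j$-cycles.

\begin{prop}
For $k\ge2$ there is $\eps>0$ such that the following holds for large $n$. Suppose that in a $k$-dimensional complex on $n$ vertices, for each $0\le j<k$, the nontrivial spectrum of $\Delta_j^+$ lies in $[(1-\eps)d_j,(1+\eps)d_j]$, where $d_j\ge2(\log n)^{1000}$. Then the complex has a tight Hamilton cycle.
\end{prop}

\begin{proof}
Put $d_{-1}=n$ and $p_j=d_j/d_{j-1}$. It is shown in the proof of the Descent Lemma of \cite{Par} that $\|d_jI-\Delta_j^+-p_j\Delta_j^-\|\le2\eps d_j$. Let $\tau$ be a cell with $j$ vertices, and let $A$ and $D$ be the adjacency and degree matrices of its link. The principal submatrix of this operator on the cells $\tau v$ is
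\[
d_jI-D+A-p_j(J+jI).
\]
Its diagonal shows that every cell with $j+1$ vertices has degree $(1\pm3\eps)d_j$, and then $\|A-p_jJ\|\le6\eps d_j$. So the uniform measure on the top cells satisfies Lemma~\ref{lem:link} with $L'=\varnothing$ and $\delta=O(\eps)$, and Theorem~\ref{thm:complex} applies.
\end{proof}

For graphs, the full clique complex need not be an expander, since some cliques have atypical common neighbourhoods. We remove these, and compensate for vertices of atypical degree by weights. We use the following converse to the Expander Mixing Lemma \cite[Lemma 3.3]{BL}. If a symmetric matrix $M$ has absolute row sums at most $D$, diagonal entries at most $a\le D$ in absolute value, and $|\mathbf 1_X^{\top}M\mathbf 1_Y|\le a\sqrt{|X||Y|}$ for all disjoint $X,Y$, then $\|M\|=O(a(1+\log(D/a)))$.

\begin{proof}[Proof of Theorem~\ref{thm:powers}]
We may assume $\beta\le1$. Implicit constants now depend on $k$ and $\beta$. Take $\eps$ small and $n$ large, and put $\delta=\sqrt\eps$ and $b=\beta/2$.

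First we bound $p$. Let $Y$ be a set of $\lceil\eps p^kn\rceil$ vertices, so that $e(Y,V\setminus Y)\le2pn|Y|$. If $p|Y|\le1/8$, then at least $n/2$ vertices outside $Y$ have no neighbour in $Y$, contrary to pseudorandomness. Hence $p=\Omega(n^{-1/(k+1)})$, and
\begin{equation}\label{eq:poly}
\eps p^kn\ge n^{1/(k+2)}.
\end{equation}
Next, if $\Gamma\subseteq V$ has $|\Gamma|\ge\frac b2p^{k-1}n$, then
\begin{equation}\label{eq:typical}
|N(v)\cap\Gamma|=(1\pm\delta)p|\Gamma|\quad\text{for all but at most }2\eps p^kn\text{ vertices }v.
\end{equation}
Otherwise some set $Y$ of $\lceil\eps p^kn\rceil$ vertices deviates in one direction. But $|Y|=O(\eps)p|\Gamma|$, so
\[
\sum_{v\in Y}|N(v)\cap\Gamma|=e(Y,\Gamma\setminus Y)\pm|Y|^2=(1\pm O(\eps))p|Y||\Gamma|,
\]
a contradiction.

\emph{The complex.} Let $B$ be the set of exceptions in \eqref{eq:typical} for $\Gamma=V$, and put $V_0=V\setminus B$. At each vertex of $B$ keep exactly $\lceil bpn\rceil$ edges, all going to $V_0$, and delete the other edges. A clique $\sigma$ of the resulting graph has at most one vertex in $B$. Put $b_\sigma=b$ if it has one, and $b_\sigma=1$ otherwise. Let $\Gamma(\sigma)$ be its common neighbourhood in $V_0$. Call $\sigma$ \emph{typical} if
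\[
|\Gamma(\sigma)|=(1\pm2\delta)^{|\sigma|+1}\,b_\sigma p^{|\sigma|}n.
\]
Call a clique with at most $k+1$ vertices \emph{good} if all its subsets of size at most $k$ are typical. The empty set and all single vertices are good.

Let $\sigma$ be good, with $j\le k$ vertices. Apply \eqref{eq:typical} to $\Gamma(\tau)$ for each $\tau\subseteq\sigma$ with $|\tau|\le k-1$. We obtain that
\begin{equation}\label{eq:extend}
\sigma v\text{ is good for all but }O(\eps)p^kn\text{ vertices }v\in\Gamma(\sigma).
\end{equation}
So $\sigma$ has $(1\pm O(\delta))b_\sigma p^jn$ good extensions by a vertex of $V_0$. It has at most $|B|\le2\eps p^kn$ extensions by a vertex of $B$, and none if it meets $B$.

Give each ordered good $(k+1)$-clique $\sigma$ the weight $b_\sigma^{-k}$, and let $\mu$ be the normalized measure. Let $Z(\sigma)$ be the total weight of the ordered good $(k+1)$-cliques which begin with $\sigma$. Downward induction on $j=|\sigma|$ gives
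\[
Z(\sigma)=(1\pm O(\delta))\,b_\sigma^{1-j}\prod_{i=j}^kp^in
\]
for good $\sigma$, with extensions into $B$ contributing a fraction $O(\eps)$. Thus the cells of $\mu$ are the good cliques, and $\mu(v)=(1\pm O(\delta))/n$ for \emph{every} vertex $v$. For a cell $\sigma$ with $j\le k$ vertices we get $\mu(B\mid\sigma)=O(\eps)$, $\mu(v\mid\sigma)=O(1/(p^jn))$ for all $v$, and
\begin{equation}\label{eq:cond}
\mu(v\mid\sigma)=\frac{1\pm O(\delta)}{b_\sigma p^jn}\quad\text{if }v\in V_0\text{ and }\sigma v\text{ is good}.
\end{equation}
Also $\mu(\sigma)\ge n^{-k}/2$ on $\Omega_k$. In view of \eqref{eq:poly}, it remains only to bound the spectra of the links.

\emph{The links.} Let $\tau$ be a cell with at most $k-1$ vertices. Let $L$ and $L'$ be the parts of its link in $V_0$ and in $B$, and let $A$ be the adjacency matrix of the link on $L$. Put $D=p|L|\ge\frac b2p^kn$. The rows of $A$ sum to at most $2D$. By \eqref{eq:extend}, $A$ differs from the adjacency matrix of the original graph on $L$ in $O(\eps)D$ entries per row.

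For disjoint $X,Y\subseteq L$ with $|Y|\le|X|$, we claim that $|e(X,Y)-p|X||Y||=O(\eps)D|X|$. If $|Y|<\eps p^kn$, both terms are at most $|X||Y|=O(\eps)D|X|$. If $|Y|\ge\eps p^kn$ and $|X|\ge\eps p^{k-1}n$, the claim follows from pseudorandomness. In the remaining case, enlarge $X$ to a set of size $\lceil\eps p^{k-1}n\rceil$ disjoint from $Y$; this shows that both terms are $O(\eps)p^kn|Y|$.

Consequently $|\mathbf 1_X^{\top}(A-pJ)\mathbf 1_Y|$ is at most $O(\eps)D|X|$. It is also at most $3D|Y|$, and hence it is $O(\sqrt\eps)D\sqrt{|X||Y|}$. The lemma of Bilu and Linial gives $\|A-pJ\|=O(\sqrt\eps\log(1/\eps))D$. Together with \eqref{eq:cond}, this verifies the hypotheses of Lemma~\ref{lem:link}, with a parameter which tends to zero with $\eps$. So Theorem~\ref{thm:complex} applies, and a tight Hamilton cycle of $\mu$ is the $k$-th power of a Hamilton cycle in the graph.
\end{proof}

\subsection{Sharpness for squares}

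The obstruction is a vertex whose neighbourhood has the expected density, but whose triangles lead nowhere else. We use the theorem of Tikhomirov and Youssef \cite{TY} that for $N^{1/2}\le D\le N/2$, with $ND$ even, a uniformly random $D$-regular graph on $N$ vertices has $\lambda=O(\sqrt D)$ with probability at least $1-1/N$.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
The zeros of $Q(x,y,z)=xz-y^2$ in $S=\F_q^3$ form $q+1$ lines through the origin, which are the points of a conic in the projective plane. A plane through the origin contains at most two of these lines, and exactly $q(q-1)/2$ planes contain none. Call the $q^2(q-1)/2$ translates of the latter planes \emph{external}. Define a graph on $\{v\}\cup S\cup Y$ as follows.
\begin{enumerate}
\item Distinct $s,s'\in S$ are adjacent if $Q(s-s')=0$, and $v$ is adjacent to all of $S$.
\item For each external plane, $Y$ has $2q$ vertices whose neighbourhood in $S$ is that plane. Thus $|Y|=q^3(q-1)$.
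\item On $Y$ we place a $(q^3-q^2)$-regular graph with $\lambda=O(q^{3/2})$, given by \cite{TY}.
\end{enumerate}
There are $q^4+1$ vertices. The numbers of neighbours which a vertex of $\{v\}$, $S$ or $Y$ has in each of these three parts are the rows of
\[
\begin{pmatrix}0&q^3&0\\1&q^2-1&q^3-q^2\\0&q^2&q^3-q^2\end{pmatrix}.
\]
So the graph is $q^3$-regular. Apart from $q^3$, the eigenvalues of this matrix have sum $-1$ and product $q^2-q^3$, so they are $O(q^{3/2})$. This accounts for the functions which are constant on each part.

Now consider functions with sum zero on each part. The graph on $S$ is a Cayley graph, with nontrivial eigenvalues $iq-(q+1)$ for $i\in\{0,1,2\}$. The graph on $Y$ contributes $O(q^{3/2})$. A point of $S$ lies on $q^2+q+1$ affine planes, and two points lie on $q+1$. So for $f$ with sum zero on $S$,
\[
\sum_{y\in Y}\Bigl(\sum_{s\in N(y)\cap S}f(s)\Bigr)^2\le2q\sum_{\text{affine planes }H}f(H)^2=2q^3\|f\|^2.
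\]
Altogether $\lambda=O(q^{3/2})$. Replace every vertex by an independent set of size $t$, and every edge by a complete bipartite graph. This multiplies $n$, $d$ and $\lambda$ by $t$, and gives $\lambda=O(tq^{3/2})=O((d/n)^{5/2}n)$.

External planes are independent sets, so no vertex of $Y$ is adjacent to both ends of an edge inside $\{v\}\cup S$. The same is true of the copies of these vertices. In the square of a Hamilton cycle, a copy of $v$ is followed by a copy of a vertex of $S$, and each later vertex is adjacent to the two before it. By induction no copy of a vertex of $Y$ is ever reached, which is impossible.
\end{proof}

\section{Questions}\label{sec:questions}

We end with three problems.

$\bullet$\ \ Is the exponent $k+1/2$ in Theorem~\ref{thm:powers} optimal for $k\ge3$? An analogue of our example would have a vertex whose neighbourhood meets most other neighbourhoods in a $K_k$-free set. This ties the question to the construction of dense clique-free pseudorandom graphs.

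$\bullet$\ \ Does Theorem~\ref{thm:complex} hold when $(\log n)^{-1000}$ is replaced by a small constant? This would be the analogue for complexes of the main result of \cite{DMMPS}. Our gadgets are too large for it.

$\bullet$\ \ Which other spanning graphs of bounded degree are forced by $\lambda\le\eps(d/n)^{k+1/2}n$? Bounded-degree $k$-trees are a natural first case, since they too are built by moving between adjacent cliques.

\begin{thebibliography}{99}\small
\bibitem{AP} V.~L. Alev and O.~Parzanchevski, \emph{Sequential sweeps and high dimensional expansion}, preprint, 2023.
\bibitem{ABHKP} P.~Allen, J.~B\"ottcher, H.~H\`an, Y.~Kohayakawa and Y.~Person, \emph{Powers of Hamilton cycles in pseudorandom graphs}, Combinatorica 37 (2017).
\bibitem{Alo} N.~Alon, \emph{Explicit Ramsey graphs and orthonormal labelings}, Electron. J. Combin. 1 (1994).
\bibitem{AKS} N.~Alon, J.~H. Kim and J.~Spencer, \emph{Nearly perfect matchings in regular simple hypergraphs}, Israel J. Math. 100 (1997).
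\bibitem{BL} Y.~Bilu and N.~Linial, \emph{Lifts, discrepancy and nearly optimal spectral gap}, Combinatorica 26 (2006).
\bibitem{CFNS} D.~Conlon, A.~Ferber, R.~Nenadov and N.~\v Skori\'c, \emph{Almost-spanning universality in random graphs}, Random Structures Algorithms 50 (2017).
\bibitem{DK} I.~Dinur and T.~Kaufman, \emph{High dimensional expanders imply agreement expanders}, FOCS 2017.
\bibitem{DMMPS} N.~Dragani\'c, R.~Montgomery, D.~Munh\'a Correia, A.~Pokrovskiy and B.~Sudakov, \emph{Hamiltonicity of expanders: optimal bounds and applications}, preprint, 2024.
\bibitem{Fre} D.~A. Freedman, \emph{On tail probabilities for martingales}, Ann. Probab. 3 (1975).
\bibitem{GGJKO} S.~Glock, S.~Gould, F.~Joos, D.~K\"uhn and D.~Osthus, \emph{Counting Hamilton cycles in Dirac hypergraphs}, Combin. Probab. Comput. 30 (2021).
\bibitem{Hax} P.~E. Haxell, \emph{A condition for matchability in hypergraphs}, Graphs Combin. 11 (1995).
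\bibitem{Jan} S.~Janson, \emph{Poisson approximation for large deviations}, Random Structures Algorithms 1 (1990).
\bibitem{KSS} M.~Krivelevich, B.~Sudakov and T.~Szab\'o, \emph{Triangle factors in sparse pseudo-random graphs}, Combinatorica 24 (2004).
\bibitem{KO} D.~K\"uhn and D.~Osthus, \emph{On P\'osa's conjecture for random graphs}, SIAM J. Discrete Math. 26 (2012).
\bibitem{Mor} P.~Morris, \emph{Clique factors in pseudorandom graphs}, J. Eur. Math. Soc. (2025).
\bibitem{NS} R.~Nenadov and N.~\v Skori\'c, \emph{Powers of Hamilton cycles in random graphs and tight Hamilton cycles in random hypergraphs}, Random Structures Algorithms 54 (2019).
\bibitem{Opp} I.~Oppenheim, \emph{Local spectral expansion approach to high dimensional expanders part I: Descent of spectral gaps}, Discrete Comput. Geom. 59 (2018).
\bibitem{Par} O.~Parzanchevski, \emph{Mixing in high-dimensional expanders}, Combin. Probab. Comput. 26 (2017).
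\bibitem{RRS} V.~R\"odl, A.~Ruci\'nski and E.~Szemer\'edi, \emph{A Dirac-type theorem for 3-uniform hypergraphs}, Combin. Probab. Comput. 15 (2006).
\bibitem{TY} K.~Tikhomirov and P.~Youssef, \emph{The spectral gap of dense random regular graphs}, Ann. Probab. 47 (2019).
\end{thebibliography}

\end{document}
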